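# Embedding real algebraic sets into spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which real algebraic subsets of complex projective space can be embedded into a sphere by a rational mapping. For a hypersurface $M\subset\mathbb P^n$, $n\ge2$, the condition is that the Levi form be definite and that no Segre variety of a point of $M$ meet $M$ a second time. For a general hypersurface of given bidegree, the same condition decides whether some open piece has a nonconstant holomorphic mapping into a sphere of any dimension. In contrast, a general real hypersurface of total degree at least three in $\mathbb C^n$ has no such mapping.

**Contents**

- §0. Introduction
- §1. Segre varieties and rational hulls
- §2. Positive Hermitian forms with prescribed values
- §3. Holomorphic mappings into spheres

## 0. Introduction

A *Hermitian form* of degree $d$ on $\mathbb C^{n+1}$ is a polynomial $\rho(z,\bar w)$, homogeneous of degree $d$ in $z$ and in $\bar w$, such that $\rho(z,\bar z)$ is real. A set $A\subset\mathbb P^n$ is *real algebraic* if it is the common zero set of a family of such functions $\rho(z,\bar z)$. Its *complexification* is
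$$\mathcal A=\{(z,w)\in\mathbb P^n\times\overline{\mathbb P^n}:\ \rho(z,\bar w)=0\text{ for every Hermitian form }\rho\text{ vanishing on }A\}.$$
The *Segre variety* of a point $w$ is $Q_w=\{z:(z,w)\in\mathcal A\}$. We say that $A$ *embeds rationally in a sphere* if, for some $N$, there is a rational mapping $f$ into $\mathbb C^N$ which is a holomorphic embedding of a neighborhood of $A$ and satisfies $\|f\|=1$ on $A$.

The theorem of Baouendi, Ebenfelt and Rothschild [BER], and its counterparts in positive codimension [H], [Z], show that holomorphic mappings between real algebraic sets are usually algebraic. They do not say whether any such mappings exist. When the target is a sphere, this is the embedding problem, which goes back to Webster [W2] and Forstnerič [Fo]. Our first result solves it for rational embeddings, in any codimension and with arbitrary singularities.

The *rational hull* $\widehat K$ of a compact set $K\subset\mathbb P^n$ consists of the points $z$ such that every complex algebraic hypersurface through $z$ meets $K$. Let $\mathcal I(A)$ be the set of functions $\sum c_j\rho_j/\|z\|^{2\deg\rho_j}$, where the $\rho_j$ are Hermitian forms vanishing on $A$ and the $c_j$ are smooth real functions near $A$.

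**Theorem 1.** *A nonempty real algebraic set $A\subset\mathbb P^n$ embeds rationally in a sphere if and only if the following two conditions hold.*

1. *$Q_w\cap\widehat A\subset\{w\}$ for every $w\in\widehat A$.*
2. *Some $\varphi\in\mathcal I(A)$ is strictly plurisubharmonic near $A$ and negative on $\widehat A\setminus A$ near $A$.*

*In that case there are a homogeneous polynomial $q$ and a basis $p_1,\dots,p_N$ of the homogeneous polynomials of degree $\deg q$ such that $\sum|p_j|^2=|q|^2$ on $A$.*

For hypersurfaces the hull disappears from the statement. By a *real algebraic hypersurface* we mean a nonempty real algebraic set $M$ such that the Hermitian forms vanishing on $M$ are the multiples of a single form $\rho$. Singular points are allowed.

**Theorem 2.** *Let $M=\{\rho=0\}\subset\mathbb P^n$, $n\ge2$, be a real algebraic hypersurface. Then $M$ embeds rationally in a sphere if and only if both of the following hold.*

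- (G1) *$\rho(a,\bar b)\ne0$ for all distinct $a,b\in M$.*
- (G2) *For $a\in M$, we have $\partial\bar\partial\rho(a)(v,\bar v)\neq0$ for every tangent vector $v\ne0$ to $\mathbb P^n$ at $a$ with $\partial\rho(a)v=0$.*

We write (G) for the two conditions together. At a smooth point, (G2) means that $M$ is strictly pseudoconvex. Condition (G) is open and semialgebraic in the coefficients of $\rho$, so it can be decided by elimination.

Quillen's theorem, in its inhomogeneous form, says that a real polynomial which is positive on the unit sphere agrees there with a sum of squared moduli of holomorphic polynomials [Q], [CD1]. A set on which the same holds is said to have the *Quillen property*. D'Angelo asked whether all algebraic strictly pseudoconvex boundaries have it, and Putinar and Scheiderer [PS1] showed that they do not.

**Corollary.** *Let $M$ be as in Theorem 2. Assume that $M$ does not meet the hyperplane at infinity, and choose the sign of $\rho$ to be positive there. Then $M\subset\mathbb C^n$ has the Quillen property if and only if (G) holds and $\{\rho\le0\}$ is polynomially convex.*

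We next turn to mappings which are neither global nor assumed to be rational. Call a Hermitian form $\rho$ *general* if:

- the hypersurface $\rho(z,\bar w)=0$ is nonsingular;
- the matrix of coefficients of $\rho$ is invertible;
- $\rho(\cdot,\bar a)$ is irreducible whenever $\rho(a,\bar a)=0$.

In each degree $d\geq3$, the forms which are not general lie in a proper real algebraic subset (Remark 3.1.3).

**Theorem 3.** *Let $n\ge2$.*

(a) *Let $A\subset\mathbb P^n$ be defined by fewer than $n$ Hermitian forms, whose zero sets in $\mathbb P^n\times\overline{\mathbb P^n}$ meet transversally. Then every germ of a holomorphic mapping sending a piece of $A$ into a sphere is rational. In particular, if $A$ is connected, conditions (1) and (2) are necessary and sufficient for a holomorphic embedding of a neighborhood of $A$ which sends $A$ into a sphere.*

(b) *Let $\rho$ be general and $M=\{\rho=0\}\neq\emptyset$. Some open piece of $M$ admits a nonconstant holomorphic mapping into some sphere if and only if (G) holds.*

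Both alternatives in (b) occur on open sets of forms, among hypersurfaces arbitrarily close to the sphere (Example 3.3.1). The answer changes if hypersurfaces are counted by total degree in $\mathbb C^n$, because the projective closure then contains the hyperplane at infinity.

**Theorem 4.** *Let $n\ge2$ and $e\ge3$. For all real polynomials $\rho$ of degree at most $e$ on $\mathbb C^n$, outside a proper real algebraic subset, no open piece of $\{\rho=0\}$ admits a nonconstant holomorphic mapping into a sphere of any dimension.*

A smooth CR mapping from a minimal real analytic hypersurface into a sphere is holomorphic near a dense open set [MMZ]. Hence Theorems 3(b) and 4 also hold for $C^\infty$ CR mappings. We do not settle the local problem for every special algebraic hypersurface. Such a hypersurface may embed only after a change of projective model (Example 3.3.2).

Some history is in order. Webster [W1] proved that local equivalences of Levi nondegenerate algebraic hypersurfaces are algebraic. He also observed that these hypersurfaces embed in hyperquadrics, in general of indefinite signature [W2]. Forstnerič [Fo] and Faran [Fa] showed that real analytic strictly pseudoconvex hypersurfaces need not embed in spheres, although compact ones in $\mathbb C^n$ embed in the sphere of $\ell^2$ (Lempert [L]).

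In the algebraic case, negative results were obtained by Huang and Zaitsev [HZ], by Huang, Li and Xiao [HLX] for spheres of a fixed dimension, and by Kossovskiy and Xiao [KX] in low codimension. Huang and Xiao [HX] constructed compact strictly pseudoconvex algebraic hypersurfaces which embed in no sphere. Their obstruction is a Segre variety returning to the hypersurface. The necessity of (G) at finite points also appears in the work of D'Angelo and Putinar [DP] and of Putinar and Scheiderer [PS1], [PS2].

The closest positive result known to us is the isometric embedding theorem of Catlin and D'Angelo [CD2], which treats circle bundles under a global Cauchy–Schwarz inequality. The main point of the present paper is that the Segre obstruction is the only one, without any symmetry.

The new step is the construction of an exact algebraic identity from a Kähler potential. We build a metric $R$ on a line bundle which agrees with $|q|^2$ on $A$, and for which $q(z)\overline{q(w)}$ has norm less than one on $\mathcal A$ off the diagonal. On $\mathcal A$, the kernel $q(z)^m\overline{q(w)}{}^m$ is then exponentially close to an approximate Bergman kernel, whose eigenvalues are only polynomially small. The error can therefore be absorbed without losing positivity.

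Several of the tools are known. The local reproducing formula is as in [CD2] and [BBS], and the extension lemma is due to Zhang [Zh] and Bost [B]. Potentials are glued near rationally convex sets in the manner of Duval and Sibony [DS]. Monodromy was used to prove rationality in [HLX]. We prove the versions that we need.

In §1 we prove the necessity in Theorem 1 and study condition (G). The embeddings are constructed in §2. In §3 we treat local mappings, give examples, and complete the proofs.

## 1. Segre varieties and rational hulls

### 1.1. Preliminaries

We identify $\mathbb C^n$ with $\{z_0\ne0\}$. Let $H_k$ be the space of homogeneous polynomials of degree $k$ on $\mathbb C^{n+1}$, and put $\Delta_A=\{(a,a):a\in A\}$.

A Hermitian form of degree $k\geq1$ is *positive definite* if it equals $\|p\|^2$, where $p$ is a basis of $H_k$. For $0\neq q\in H_k$, the mapping $p/q$ is then a closed embedding of $\{q\ne0\}$, and $\log(\|p\|^2/|q|^2)$ is strictly plurisubharmonic there.

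A rational mapping which is holomorphic near $A$ can be written $f=p/q$ with $q\ne0$ on $A$. If $\|f\|=1$ on $A$, then the form $\|p\|^2-|q|^2$ vanishes on $A$, and so
$$\langle f(z),f(w)\rangle=1\qquad\text{for }(z,w)\in\mathcal A,\quad q(z)q(w)\ne0.\tag{1.1.1}$$

The hull $\widehat K$ is compact and *rationally convex*, that is, equal to its own hull. A rational function $g$ without poles on $K$ has no poles on $\widehat K$, and
$$|g(z)|\le\max_K|g|,\qquad z\in\widehat K.\tag{1.1.2}$$

**Lemma 1.1.1.** *Let $K,E\subset\mathbb P^n$ be nonempty compact sets with $E\cap\widehat K=\emptyset$. There are $q\in H_k$ and a positive definite form $\|p\|^2$ of degree $k$ such that $\|p\|<|q|$ on $K$ and $\|p\|>|q|$ on $E$. If $K\subset\mathbb C^n$ is polynomially convex, $q$ can be taken to be a power of $z_0$.*

*Proof.* For $x\in E$, choose $q_x$ vanishing at $x$ and nowhere on $K$. A constant multiple $u_x$ of $\|z\|^{2\deg q_x}/|q_x|^2$ is less than $1/2$ on $K$ and greater than $1$ near $x$. Finitely many of these neighborhoods, corresponding to $u_1,\dots,u_l$, cover $E$.

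Put $q=\prod q_j^s$ and $k=\deg q$. For $s$ large and $\epsilon>0$ small, the positive definite form
$$\|p\|^2=|q|^2\sum u_j^s+\epsilon\|z\|^{2k}$$
has the required properties.

In the polynomially convex case, take $q_x=z_0$ if $x$ is at infinity. Otherwise take $u_x=|g|^2$, where $g$ is a polynomial separating $x$ from $K$. $\square$

**Lemma 1.1.2.** *Suppose that $f=p/q$ is a closed embedding of $\{q\ne0\}$, and that $K$ is open and closed in $Z=\{q\neq0,\ \|f\|\le1\}$. Then $K$ is rationally convex. If $q$ is a power of $z_0$, then $K$ is polynomially convex.*

*Proof.* The set $f(Z)$ is polynomially convex. By the Oka–Weil theorem, the function equal to $0$ on $K$ and to $1$ on $Z\setminus K$ is a uniform limit of polynomials in $f$. Thus every point of $\{q\neq0\}\setminus K$ is separated from $K$ by a polynomial in $f$. $\square$

### 1.2. Necessity of the conditions

**Proposition 1.2.1.** *If $A$ embeds rationally in a sphere, then (1) and (2) hold.*

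*Proof.* Let $f$ be the embedding. By (1.1.2), $f$ is holomorphic near $\widehat A$ and $\|f\|\le1$ on $\widehat A$. We claim that $\|f\|<1$ on $\widehat A\setminus A$.

Suppose that $x\in\widehat A\setminus A$ and that $\zeta=f(x)$ is a unit vector. At most one point of $A$ is mapped to $\zeta$. Choose a rational function $g$ without poles on $A$ which equals $1$ at $x$ and vanishes at that point, if there is one. The functions
$$g\cdot\big((1+\langle f,\zeta\rangle)/2\big)^j$$
equal $1$ at $x$ and tend uniformly to $0$ on $A$. This contradicts (1.1.2), and the claim follows.

Hence $\varphi=\|f\|^2-1$ satisfies (2). If $z,w\in\widehat A$ and $z\in Q_w$, then (1.1.1) forces $f(z)=f(w)$ to be a unit vector. By the claim $z,w\in A$, and so $z=w$. $\square$

### 1.3. The geometry of condition (G)

Let $n\ge2$, and let $\rho$ be any Hermitian form of degree $d$. Put
$$r=\rho/\|z\|^{2d},\qquad M=\{r=0\},\qquad K=\{r\le0\},\qquad Q_w=\{\rho(\cdot,\bar w)=0\}.$$
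For $a\in M$, let $T_a=\ker\partial r(a)$, and let $L_a$ be the restriction of $\partial\bar\partial r(a)$ to $T_a$. In an affine chart, using $\rho$ instead of $r$ only multiplies $L_a$ by a positive number. In such a chart,
$$\rho(z,\bar z)-\rho(z,\bar a)-\rho(a,\bar z)+\rho(a,\bar a)=\partial\bar\partial\rho(a)(z-a,\overline{z-a})+O(|z-a|^3).\tag{1.3.1}$$

Condition (G) is open. Indeed, let $\rho_\nu\to\rho$. A failure of (G2) for all $\rho_\nu$ passes to the limit. If (G1) fails for $\rho_\nu$ at $a_\nu\neq b_\nu$, pass to a convergent subsequence. Either the limits are distinct and (G1) fails for $\rho$, or they coincide and (G2) fails by (1.3.1).

**Lemma 1.3.1.** *Assume (G), and assume that $M$ has at least two points. After replacing $\rho$ by $-\rho$ if necessary:*

(i) *$r>0$ on $Q_a\setminus\{a\}$ for all $a\in M$;*

(ii) *$L_a$ is positive definite for all $a\in M$;*

(iii) *$Q_w\cap K\subset\{w\}$ for all $w\in K$.*

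*Proof.* By (G1), each $Q_a$ with $a\in M$ is a hypersurface meeting $M$ only at $a$. If $X$ is an irreducible component of $Q_a$, then $X\setminus\{a\}$ is connected, so $r$ has a constant sign on it. For $b\in M\setminus\{a\}$, every component of $Q_b$ meets $X$, since $n\ge2$. The points of intersection differ from $a$ and $b$. All these signs therefore agree, which gives (i).

Let $z\to a$ within $Q_a\setminus\{a\}$. By (i) and (1.3.1), there is a vector $0\ne v\in T_a$ with $L_a(v)\ge0$. Since $T_a\setminus\{0\}$ is connected, (ii) follows from (G2).

For $w\in M$, (iii) follows from (i). Suppose that $r(w)<0$. By (i), $w$ lies on no $Q_a$ with $a\in M$, and so by symmetry $Q_w\cap M=\emptyset$. The hypersurface $Q_w$ is connected and meets each $Q_a$. Hence $r>0$ on $Q_w$. $\square$

**Lemma 1.3.2.** *Under the same assumptions and with this choice of sign, $K$ is rationally convex.*

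*Proof.* Choose $\epsilon_0>0$ small. For $0<\epsilon\le\epsilon_0$, the form $\rho_\epsilon=\rho-\epsilon\|z\|^{2d}$ satisfies (G). Its Levi forms are positive, by continuity. Its zero set $\{r=\epsilon\}$ separates $\mathbb P^n$, so it has more than one point. Lemma 1.3.1 thus applies to $\rho_\epsilon$ without a change of sign.

If $r(x)=\epsilon$, the hypersurface $\{\rho_\epsilon(\cdot,\bar x)=0\}$ meets $\{r\le\epsilon\}$ only at $x$, and so it misses $K$. Therefore
$$\widehat K\cap\{0<r\le\epsilon_0\}=\emptyset.$$

Apply Lemma 1.1.1 with $E=\{r=\epsilon_0\}$. The set $\{\|p\|\le|q|\}\cap\{r<\epsilon_0\}$ contains $K$, and it is rationally convex by Lemma 1.1.2. Hence $\widehat K\subset\{r<\epsilon_0\}$, and so $\widehat K=K$. $\square$

## 2. Positive Hermitian forms with prescribed values

### 2.1. Two estimates

By a *metric of degree $k$* we mean a smooth positive function $R$ on $\mathbb C^{n+1}\setminus\{0\}$ such that $R(tz)=|t|^{2k}R(z)$ and $\omega=\frac{i}{2\pi}\partial\bar\partial\log R$ is a Kähler form on $\mathbb P^n$.

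In this subsection $R$ is real analytic. Near the diagonal of $\mathbb P^n\times\overline{\mathbb P^n}$ it has a polarization $R(z,\bar w)$, and
$$\frac{|R(z,\bar w)|^2}{R(z)R(w)}=e^{-\psi(z,w)},\qquad\psi(z,w)\ge c\operatorname{dist}(z,w)^2.\tag{2.1.1}$$
Here and below, $c$ and $C$ denote positive constants independent of $m$.

Put $dV=\omega^n/n!$. For a section $s$ of $\mathcal O(km)$, let $|s|_m=|s|R^{-m/2}$, and let $\|s\|$ be the norm of $|s|_m$ in $L^2(dV)$. For a kernel $F(z,w)$ homogeneous of degree $km$ in $z$ and in $\bar w$, put
$$|F|_m=|F|\,(R(z)R(w))^{-m/2}.$$
We let $F$ act on sections by
$$(Fs)(z)=\int F(z,w)s(w)R(w)^{-m}\,dV(w).$$

Fix a smooth symmetric function $0\le\chi\le1$ on $\mathbb P^n\times\overline{\mathbb P^n}$, equal to $1$ near the diagonal and supported in a sufficiently small neighborhood of it. Set
$$\kappa_m(z,w)=\chi(z,w)R(z,\bar w)^m.$$

**Lemma 2.1.1.** *For $m$ large, the following hold.*

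(i) *$\|m^n\kappa_ms-s\|\le Cm^{-1/2}\|s\|$ for all $s\in H_{km}$.*

(ii) *There is a polynomial $T_m(z,\bar w)$ of bidegree $(km,km)$ with $\sup|T_m-\kappa_m|_m\le Ce^{-cm}$.*

*Proof.* (i) Fix $z$, normalized by $R(z)=1$. Then $e(w)=R(w,\bar z)$ is a holomorphic frame near $z$, with $|e|_1^2=e^{-\psi}$, where $\psi=\psi(z,\cdot)$. Choose coordinates $x$ centered at $z$ in which
$$\psi=|x|^2+O(|x|^3),\qquad dV=\pi^{-n}(1+O(|x|))\,d\lambda,$$
where $\lambda$ is Lebesgue measure. This can be done uniformly in $z$. We take the support of $\chi$ so small that $|\psi-|x|^2|\le|x|^2/4$ on it.

Write $s=ge^m$. Then
$$|s|_m=|g|e^{-m\psi/2},\qquad s(z)=g(0),\qquad(\kappa_ms)(z)=\int\chi\,g\,e^{-m\psi}\,dV.$$
On a fixed ball $|x|<\eta$ where $\chi=1$, the mean value property gives
$$m^n\pi^{-n}\int_{|x|<\eta}g\,e^{-m|x|^2}\,d\lambda=\big(1-O(e^{-cm})\big)g(0).$$
Comparing the two integrals, we obtain
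$$|m^n\kappa_ms-s|_m(z)\le Cm^n\int\Big[(t+mt^3)e^{-cmt^2}+e^{-cm}\Big]\,|s|_m(w)\,dV(w),$$
where $t=\operatorname{dist}(z,w)$. The kernel on the right is symmetric, and its integral in either variable is $O(m^{-1/2})$. Schur's test proves (i).

(ii) Regard $\kappa_m$ as a smooth section of the $m$th power of a positive line bundle on the complex manifold $\mathbb P^n\times\overline{\mathbb P^n}$. The form $\bar\partial\kappa_m=R^m\bar\partial\chi$ is supported away from the diagonal. By (2.1.1), its norm is $O(e^{-cm})$.

For large $m$, Hörmander's theorem gives a solution of $\bar\partial u=\bar\partial\kappa_m$ with $L^2$ norm $O(e^{-cm})$. On balls of radius $1/m$ the metric is comparable to a constant one in a suitable holomorphic frame. The interior estimate for $\bar\partial$ on these balls gives
$$\sup|u|_m\le C\big(m^{2n}\|u\|_{L^2}+\sup|\bar\partial u|_m\big).$$
Take $T_m=\kappa_m-u$. $\square$

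**Lemma 2.1.2** (cf. [Zh], [B]). *For each $\epsilon>0$ there is a constant $C_\epsilon$ with the following property. For every $m\ge1$ and every polynomial $F(z,\bar w)$ of bidegree $(km,km)$, there is a polynomial $E$ of the same bidegree such that $E=F$ on $\mathcal A$ and*
$$\sup|E|_m\le C_\epsilon e^{\epsilon m}\sup_{\mathcal A}|F|_m.$$

*Proof.* The domain $\Omega=\{R(z)<1,\ R(w)<1\}$ in $\mathbb C^{n+1}\times\overline{\mathbb C^{n+1}}$, with $R(0)=0$, is pseudoconvex. Let $V\subset\Omega$ be the closed analytic cone over $\mathcal A$.

By Cartan's Theorem B, restriction maps $\mathcal O(\Omega)$ onto $\mathcal O(V)$. By the open mapping theorem, every bounded holomorphic function $F$ on $V$ has an extension which is bounded by $C_\epsilon\sup_V|F|$ on the compact set $\{R(z)\le e^{-\epsilon},\ R(w)\le e^{-\epsilon}\}$.

Apply this to the given polynomial, for which $\sup_V|F|=\sup_{\mathcal A}|F|_m$. Let $E$ be the part of the extension of bidegree $(km,km)$. It is obtained by averaging over a torus which preserves $V$ and the compact set. Hence $E$ extends $F|_V$ and satisfies the same bound, and the estimate follows by homogeneity. $\square$

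### 2.2. An exact identity

**Proposition 2.2.1.** *Let $q\in H_k$, and let $R$ be a real analytic metric of degree $k$ such that*

(a) *$R(z,\bar w)=q(z)\overline{q(w)}$ on $\mathcal A$ near $\Delta_A$;*

(b) *$|q(z)q(w)|^2<R(z)R(w)$ on $\mathcal A\setminus\Delta_A$.*

*Then, for all large $m$, there is a positive definite Hermitian form of degree $km$ which equals $|q|^{2m}$ on $A$.*

*Proof.* The set $\mathcal A$ meets the diagonal exactly in $\Delta_A$. We may therefore choose $\chi$ so that (a) holds on $\mathcal A\cap\operatorname{supp}\chi$. Put $F_m=q(z)^m\overline{q(w)}{}^m$. Then
$$F_m-\kappa_m=(1-\chi)F_m\qquad\text{on }\mathcal A.$$
The right side is supported in a fixed compact subset of $\mathcal A\setminus\Delta_A$. By (b), its norm is $O(e^{-cm})$. By Lemma 2.1.1(ii), we get
$$\sup_{\mathcal A}|F_m-T_m|_m\le Ce^{-cm}.$$

Apply Lemma 2.1.2 to $F_m-T_m$ with $\epsilon=c/2$, and add the resulting polynomial to $T_m$. This gives a polynomial $P_m$ such that, for some $c'>0$,
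$$P_m=F_m\ \text{ on }\mathcal A,\qquad\sup|P_m-\kappa_m|_m\le Ce^{-c'm}.\tag{2.2.1}$$
The kernels $F_m$ and $\kappa_m$ are Hermitian, and $\mathcal A$ is invariant under $(z,w)\mapsto(w,z)$. So (2.2.1) still holds when $P_m$ is replaced by its Hermitian part.

By (2.2.1) and Lemma 2.1.1(i), for all $s\in H_{km}$,
$$\langle P_ms,s\rangle\ge\big(m^{-n}-Cm^{-n-1/2}-Ce^{-c'm}\big)\|s\|^2.$$
The coefficient is positive for large $m$. In an orthonormal basis of $H_{km}$, the matrix of the operator $P_m$ is the matrix of coefficients of the form $P_m$. Hence $P_m$ is positive definite. $\square$

### 2.3. Construction of the metric

Below, $r_j=\rho_j/\|z\|^{2\deg\rho_j}$ denotes a finite family of normalized Hermitian forms whose common zero set is $A$. The family may be enlarged as needed.

**Lemma 2.3.1.** *Let $\varphi=\sum c_jr_j\in\mathcal I(A)$ be strictly plurisubharmonic near $A$. There are $c>0$ and a neighborhood $\mathcal U$ of $\Delta_A$ such that*
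$$\varphi(z)+\varphi(w)\ge c\operatorname{dist}(z,w)^2\qquad\text{on }\mathcal A\cap\mathcal U.$$
*The same $c$ and $\mathcal U$ serve for all sufficiently small $C^3$ perturbations of the $c_j$.*

*Proof.* Work in an affine chart. For a smooth function $g$, put
$$g^\sharp(z,w)=\sum_{|\beta|\le2}\frac{\bar\partial^\beta g(z)}{\beta!}(\bar w-\bar z)^\beta.$$
This operation is multiplicative up to $O(|z-w|^3)$. Moreover, $r_j^\sharp$ agrees to the same order with the polarization of $r_j$, which vanishes on $\mathcal A$. Hence $\varphi^\sharp=O(|z-w|^3)$ on $\mathcal A$.

Taylor's formula gives
$$\varphi(z)+\varphi(w)=2\operatorname{Re}\varphi^\sharp(z,w)+\partial\bar\partial\varphi(z)(w-z,\overline{w-z})+O(|z-w|^3).$$
All the error terms are controlled by the $C^3$ norms of the $c_j$. The lemma follows by compactness of $A$. $\square$

**Proposition 2.3.2.** *Let $K\ne\mathbb P^n$ be a rationally convex compact set containing $A$. Assume that (1) and (2) hold with $K$ in place of $\widehat A$. Then there exist $q$ and $R$ satisfying the hypotheses of Proposition 2.2.1. If $K\subset\mathbb C^n$ is polynomially convex, $q$ can be taken to be a power of $z_0$.*

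*Proof.* Let $\varphi_0$ be the function in (2). We write $\widetilde\max$ for a regularized maximum of sufficiently small width. It is smooth, is at least the maximum, and preserves strict plurisubharmonicity.

*Step 1. Extension to a neighborhood of $K$.* Choose a small neighborhood $U$ of $A$ and $\delta>0$ such that $\varphi_0<-4\delta$ on $K\cap\partial U$. Since $K$ misses some hypersurface, there is a smooth strictly plurisubharmonic function $\theta$ near $K$ with $|\theta|<\delta$. Define
$$\varphi_1=\widetilde\max(\varphi_0,\theta-2\delta)\ \text{ in }U,\qquad\varphi_1=\theta-2\delta\ \text{ outside }U.$$
Then $\varphi_1$ is smooth and strictly plurisubharmonic on a neighborhood $W$ of $K$. It equals $\varphi_0$ near $A$.

*Step 2. A smooth metric.* Take $\mathcal U$ from Lemma 2.3.1, so small that $\varphi_1=\varphi_0$ at both entries of each point of $\mathcal U$. Condition (1) says that $\mathcal A\cap(K\times K)=\Delta_A$. By compactness, $K$ has an open neighborhood $W_1\Subset W$, with $W_1\ne\mathbb P^n$, such that
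$$\mathcal A\cap(\overline W_1\times\overline W_1)\subset\mathcal U.$$
Let $S=\max_{\overline W_1}|\varphi_1|$.

Apply Lemma 1.1.1 with $E=\mathbb P^n\setminus W_1$, and replace $\|p\|^2$ and $q$ by high powers. The function $\tau=\log(\|p\|^2/|q|^2)$ then satisfies
$$\tau<-S-1\ \text{ on }K,\qquad\tau>2S+1\ \text{ outside }W_1.$$
Put $\varphi=\widetilde\max(\varphi_1,\tau)$ in $W_1$, and $\varphi=\tau$ elsewhere. This function is smooth and strictly plurisubharmonic on $\{q\neq0\}$. It equals $\varphi_0$ near $A$ and $\tau$ near $\{q=0\}$. Consequently $R_0=e^\varphi|q|^2$ is a smooth metric of degree $k=\deg q$.

Let $(z,w)\in\mathcal A\setminus\Delta_A$. If both points lie in $W_1$, then $(z,w)\in\mathcal U$, and
$$\varphi(z)+\varphi(w)\ge\varphi_0(z)+\varphi_0(w)>0.$$
Otherwise one of $\varphi(z),\varphi(w)$ exceeds $2S+1$, and the other is at least $-S$. Thus $R_0$ satisfies (b).

*Step 3. A real analytic metric.* Near $A$, the function $e^\varphi-1$ belongs to $\mathcal I(A)$. Away from $A$, the $r_j$ have no common zero. A partition of unity therefore gives smooth real functions $b_j$ on $\mathbb P^n$ such that
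$$R_0=|q|^2+\|z\|^{2k}\sum b_jr_j.$$
Replace the $b_j$ by real analytic functions which are close to them in $C^3$, and call the result $R$. It is again a metric, and (a) follows by polarization.

Near $A$, we have $\log(R/|q|^2)=\sum c_jr_j$, where the $c_j$ depend continuously on the $b_j$ in the $C^3$ topology. By Lemma 2.3.1, (b) holds on a neighborhood of $\Delta_A$ which does not depend on the approximation. On the compact remainder of $\mathcal A$, (b) is preserved by uniform approximation. $\square$

## 3. Holomorphic mappings into spheres

### 3.1. Rationality

We use the following two published results.

- If a generic real algebraic submanifold is minimal at a point, then every holomorphic germ there which sends it into a real algebraic set without complex curves is algebraic [Z].
- If a generic real algebraic submanifold is not minimal at a point whose CR orbit has maximal dimension, then near that point there is an algebraic holomorphic function $h$, with $\partial h\ne0$, which is real on the submanifold [BER, Lemma 3.4.1].

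**Proposition 3.1.1.** *Let $Y=\mathbb P^n$ or $\mathbb C^n$. Let $\mathcal A\subset Y\times\overline Y$ be a nonsingular irreducible variety, invariant under $(z,w)\mapsto(w,z)$, and put $A=\{z:(z,z)\in\mathcal A\}$. Assume that:*

- (R1) *$\mathcal A$ is simply connected;*
- (R2) *the generic Segre variety is nonempty and irreducible;*
- (R3) *no irreducible divisor of $\mathcal A$ lies in a product of two algebraic hypersurfaces of $Y$.*

*Then every germ of a holomorphic mapping sending a piece of $A$ into a sphere is rational.*

*Proof.* The set $\Delta_A$ is totally real of maximal dimension in $\mathcal A$, so its open pieces are Zariski dense. By (R2), the projections $\pi_1,\pi_2:\mathcal A\to Y$ are dominant. Hence $A$ is a generic submanifold at all points of a dense open subset.

Let $f$ be the germ. Move its base point $a$ to such a point, at which the CR orbit has locally maximal dimension. Then $A$ is minimal at $a$. Otherwise we would have $h(z)=\overline{h(w)}$ on $\mathcal A$ near $(a,a)$, with $h$ as above. The Zariski closure of the divisor $h(z)=h(a)$ in $\mathcal A$ would then violate (R3). It follows that $f$ is algebraic.

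Let $B\subset Y$ be a hypersurface outside of which $f$ continues holomorphically along every path. We may assume that $a\notin B$. Put
$$\mathcal A^*=\mathcal A\setminus(\pi_1^{-1}B\cup\pi_2^{-1}B),$$
and let $\Gamma$ be its fundamental group, based at $(a,a)$. Through $\pi_1$ and $\pi_2$, the group $\Gamma$ acts in two ways on the branches of $f$ at $a$. The involution of $\mathcal A$ interchanges the two actions, so $f$ has the same orbit $\mathcal O$ under both.

Let $\Gamma_i$ be the normal subgroup generated by the meridians of the components of $\pi_i^{-1}B$. By (R1), $\Gamma=\Gamma_1\Gamma_2$. By (R3), $\pi_1^{-1}B$ and $\pi_2^{-1}B$ have no common component. Therefore $\Gamma_1$ acts trivially through $\pi_2$, and $\Gamma_2$ acts trivially through $\pi_1$. Hence $\Gamma$ is transitive on $\mathcal O\times\mathcal O$.

Continue the identity $\langle f(z),f(w)\rangle=1$ along loops in $\mathcal A^*$. We find that $\langle f_1(z),f_2(w)\rangle=1$ near $(a,a)$ for all $f_1,f_2\in\mathcal O$. Thus $\|f_1-f_2\|^2=0$ on $A$, and so $f_1=f_2$.

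This shows that $f\circ\pi_1$ is single valued, hence rational, on $\mathcal A$. It is locally constant on the fibers of $\pi_1$. By (R2), it comes from a rational mapping on $Y$. $\square$

**Lemma 3.1.2.** *The complete intersection $\mathcal A$ defined by the forms in Theorem 3(a) satisfies (R1)–(R3).*

*Proof.* We have $\dim\mathcal A\ge n+1\ge3$. By the Lefschetz theorem, $\mathcal A$ is connected and simply connected, and $H^2(\mathcal A,\mathbb Z)$ has as a basis the two hyperplane classes $h_1,h_2$. The generic fiber of either projection is a nonsingular complete intersection of positive dimension, so it is irreducible.

Suppose that an effective divisor has class $k_1h_1+k_2h_2$. Intersecting it with curves in generic fibers shows that $k_1,k_2\ge0$. If the divisor is a component of $\pi_1^{-1}B$, apply this also to the residual divisor. Since $\pi_1^*B$ is a multiple of $h_1$, we get $k_2=0$. If it is also a component of $\pi_2^{-1}B'$, then $k_1=0$ as well, which is impossible. $\square$

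*Remark 3.1.3.* Let $n\ge2$ and $d\ge3$. The first two conditions in the definition of a general form fail only on proper algebraic subsets. For the third, the reducible elements of $H_d$ have codimension
$$\binom{n+d-1}{d}-n\ge n,$$
and the same is true within the hyperplane of elements vanishing at a given point $a$. So the forms $\rho$ with $\rho(a,\bar a)=0$ and $\rho(\cdot,\bar a)$ reducible have real codimension at least $2n+1$. Their union over $a\in\mathbb P^n$ is semialgebraic of positive codimension.

### 3.2. An obstruction at infinity

Let $\rho(z,\bar w)$ be the polarization of a real polynomial of total degree $e\ge3$ on $\mathbb C^n$, $n\ge2$, and let $\mathcal M$ be its zero set. Write its part of degree $e$ as $\sigma=\sum_{j=0}^e\sigma_j$, where $\sigma_j$ has degree $j$ in $z$. Consider the following conditions.

- (A1) The closure of $\mathcal M$ in $\mathbb P^{2n}$ is nonsingular and transversal to the hyperplane at infinity.
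- (A2) The polynomial $\sigma_e(z)$ defines a nonsingular reduced hypersurface in $\mathbb P^{n-1}$.
- (A3) No $\sigma_j$ is zero, and the common zero set of the $\sigma_j$ in $\mathbb P^{n-1}\times\overline{\mathbb P^{n-1}}$ is empty or of codimension at least three.

By Bertini's theorem, these are nonempty Zariski open conditions on complex polynomials in $(z,\bar w)$. The real polynomials are a real form of this space, so the conditions hold outside a proper real algebraic subset. We assume them in this subsection.

**Lemma 3.2.1.** *$\mathcal M$ satisfies (R1)–(R3).*

*Proof.* The hypersurfaces satisfying (A1) form a connected, topologically locally trivial family. Hence $\mathcal M$ is diffeomorphic to the Milnor fiber $\{\sigma=1\}$, which has the homotopy type of a bouquet of $(2n-1)$-spheres [Mi]. This gives (R1).

By (A2) and Sard's theorem, the projective closure of a generic Segre variety is nonsingular. It is therefore irreducible, which is (R2).

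A divisor violating (R3) would be a product $B\times\overline{B'}\subset\mathcal M$. Then $\sigma(\lambda u,\bar v)=0$ for all $\lambda\in\mathbb C$ and all directions $u$, $v$ at infinity of $B$, $B'$. All the $\sigma_j$ would vanish on a nonempty set of codimension two, contrary to (A3). $\square$

By (A1), $\sigma$ is irreducible. Let $\mathcal C=\{\sigma=0\}\subset\mathbb C^n\times\overline{\mathbb C^n}$.

**Lemma 3.2.2.** *Let $G_0,G_1,G_2$ be rational functions of $(u,\bar v)$, homogeneous in $u$ of degrees $j,j+l,j+2l$, where $l>0$. Assume that none has a pole along $\mathcal C$. If $G_0+G_1+G_2=0$ on $\mathcal C$, then each $G_i$ is identically zero.*

*Proof.* For generic $(u,v)$, the polynomial $\lambda\mapsto\sigma(\lambda u,\bar v)$ has $e\geq3$ distinct nonzero roots. Each root satisfies
$$G_0(u,\bar v)+\lambda^lG_1(u,\bar v)+\lambda^{2l}G_2(u,\bar v)=0.$$
If the $G_i$ are not all zero, two of the roots have the same $l$th power.

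It follows that, for some fixed $l$th root of unity $\zeta\neq1$, the irreducible hypersurface $\mathcal C$ is invariant under $(u,v)\mapsto(\zeta u,v)$. Then $\sigma(\zeta u,\bar v)$ is a constant multiple of $\sigma(u,\bar v)$. This is impossible, since $\sigma_0$ and $\sigma_1$ are both nonzero. $\square$

**Proposition 3.2.3.** *A rational mapping $f$ with $\langle f(z),f(w)\rangle=1$ on $\mathcal M$ is constant.*

*Proof.* A nonzero rational mapping $F$ has a leading part $F_*$ at infinity. This is a homogeneous rational mapping of some degree $\deg F\in\mathbb Z$, and $t^{-\deg F}F(tu)\to F_*(u)$ locally uniformly for generic $u$, as $t\to+\infty$. By Hurwitz's theorem, every point of $\mathcal C$ is a limit of points of $t^{-1}\mathcal M$. Hence the leading terms of an identity on $\mathcal M$ give an identity on $\mathcal C$.

If $\deg f<0$, we obtain $0=1$. If $\deg f>0$, then $\langle f_*(u),f_*(v)\rangle=0$ on $\mathcal C$, and Lemma 3.2.2 gives $f_*=0$. So $\deg f=0$, and $\langle f_*(u),f_*(v)\rangle=1$ on $\mathcal C$. By Lemma 3.2.2 this holds identically, so $f_*$ is a constant unit vector $\xi$.

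Suppose that $h=f-\xi\ne0$. Put $l=-\deg h>0$ and $g=\langle h,\xi\rangle$. On $\mathcal M$ we have
$$g(z)+\overline{g(w)}+\langle h(z),h(w)\rangle=0.$$
Let $k=-\deg g>0$, with $k=\infty$ if $g=0$. One of the following expressions vanishes on $\mathcal C$:
$$\begin{aligned}
&g_*(u)+\overline{g_*(v)}&&\text{if }k<2l,\\
&g_*(u)+\langle h_*(u),h_*(v)\rangle+\overline{g_*(v)}&&\text{if }k=2l,\\
&\langle h_*(u),h_*(v)\rangle&&\text{if }k>2l.
\end{aligned}$$
In the middle case the degrees in $u$ are $-2l,-l,0$. In each case Lemma 3.2.2 shows that every term is zero, a contradiction. $\square$

### 3.3. Examples

**Example 3.3.1.** Let $g$ be a real polynomial on $\mathbb C^n$, $n\geq2$, of degree at most three in $z$, and put
$$\rho_i=P_i(\|z\|^2)+\epsilon g,\qquad P_1(t)=(t-1)(t^2-3t+4),\qquad P_2(t)=(t-1)(4t^2+1).$$
Regard $\rho_1,\rho_2$ as Hermitian forms of degree three. For small $\epsilon$, both zero sets in $\mathbb P^n$ are small perturbations of the unit sphere.

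The roots of $P_1$ other than $1$ have modulus $2$. So $\rho_1$ satisfies (G) for $\epsilon=0$, and hence for small $\epsilon$. Its zero set embeds in a sphere. Diagonalizing $\rho_1$ gives only an indefinite hyperquadric, since $\rho_1$ has several eigenvalues of each sign.

For $\rho_2$ and $\epsilon=0$, the Segre variety of a point $a$ of the sphere contains the hyperplane $\langle z,a\rangle=i/2$, which crosses the sphere transversally. Thus (G1) fails for all small $\epsilon$. Whenever $\rho_2$ is general, no piece of its zero set maps nonconstantly into any sphere.

**Example 3.3.2.** Consider the ellipsoid $\|z\|^2+\operatorname{Re}\gamma(z)=1$, where $\gamma\neq0$ is a small holomorphic quadratic form. Its real Zariski closure in $\mathbb P^n$ contains the hyperplane at infinity, so (G) fails. Nevertheless, $z\mapsto(z,1-\gamma(z))$ embeds the ellipsoid in the Heisenberg model of a sphere. This mapping contracts the hyperplane at infinity. Theorem 4 shows that such a contraction is impossible for general hypersurfaces of higher degree.

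**Example 3.3.3.** Let $A$ be a rationally convex totally real submanifold, cut out by forms $r_j$ whose differentials span its conormal space at each point. Then $\varphi=\sum r_j^2$ satisfies (2). By Theorem 1, $A$ embeds rationally in a sphere exactly when $Q_a\cap A=\{a\}$ for all $a\in A$.

### 3.4. Proofs of Theorems 1 through 4

*Proof of Theorem 1.* Necessity is Proposition 1.2.1. Assume (1) and (2). Then $\widehat A\ne\mathbb P^n$. Otherwise (1) would make $\mathcal A$ a complex subvariety of the totally real diagonal, so that $A$ would be finite and $\widehat A=A$.

Propositions 2.3.2 and 2.2.1, with $K=\widehat A$, give a positive definite form $\|p\|^2$ equal to $|q^m|^2$ on $A$. In particular, $q$ has no zeros on $A$, and $p/q^m$ is the required embedding. $\square$

*Proof of Theorem 2.* Let $f$ be a rational mapping, holomorphic near $M$, with $\|f\|=1$ on $M$. Then $\|f\|^2-1=\beta r$, with $\beta$ real analytic near $M$. Therefore
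$$\|df(a)v\|^2=\beta(a)L_a(v),\qquad a\in M,\ v\in T_a.\tag{3.4.1}$$
If $f$ is an embedding, (3.4.1) gives (G2), and (1.1.1) gives (G1).

Conversely, assume (G), and choose the sign of $\rho$ as in Lemma 1.3.1. The set $K=\{r\le0\}$ is a proper subset of $\mathbb P^n$. It is rationally convex by Lemma 1.3.2, and it satisfies (1) by Lemma 1.3.1(iii). By Lemma 1.3.1(ii) and compactness, $\varphi=r+Cr^2$ is strictly plurisubharmonic near $M$ for large $C$. It is negative on $K\setminus M$ near $M$. Propositions 2.3.2 and 2.2.1 now give the embedding. $\square$

*Proof of the Corollary.* Assume (G). The hyperplane at infinity meets every $Q_a$, so the given sign of $\rho$ is that of Lemma 1.3.1.

If $K=\{\rho\le0\}$ is polynomially convex, the preceding proof allows $q$ to be a power of $z_0$. We obtain a closed polynomial embedding $f:\mathbb C^n\to\mathbb C^N$, sending $M$ into the sphere, such that the $z_j$ are linear functions of $f$.

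A real polynomial which is positive on $M$ can thus be written as $F\circ f$, with $F$ a real polynomial. Let $G\ge0$ be a real polynomial whose zero set is $f(M)$. For large $C$, the polynomial $F+CG$ is positive on the sphere. Applying Quillen's theorem to it and composing with $f$ proves the Quillen property.

Conversely, suppose that $M$ has the Quillen property. For large $C$, write $C-\|z\|^2=\|h\|^2$ on $M$, with $h$ a polynomial mapping. Then $f=(z,h)/\sqrt C$ is a closed embedding sending $M$ into the sphere. So (G) holds, and $\beta>0$ on $M$ by (3.4.1). By the maximum principle, $K\subset\{\|f\|\le1\}$. Since $\beta>0$, the set $K$ is open and closed in $\{\|f\|\le1\}$. It is polynomially convex by Lemma 1.1.2. $\square$

*Proof of Theorem 3.* The rationality in (a) follows from Lemma 3.1.2 and Proposition 3.1.1. If $A$ is connected, a mapping holomorphic near $A$ coincides with a single rational mapping, and Theorem 1 applies.

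In (b), sufficiency follows from Theorem 2. Suppose that a piece of $M$ has a nonconstant holomorphic mapping $f$ into a sphere. By (a), $f$ is rational, and (1.1.1) holds on the irreducible hypersurface $\mathcal M=\{\rho(z,\bar w)=0\}$.

The hypersurface $M$ is minimal at every point. Indeed, a complex hypersurface germ in $M$ would give a product of hypersurfaces in $\mathcal M$, contrary to (R3). A theorem of Shafikov and Verma [SV, Theorem 1.1] states that a holomorphic germ from a smooth minimal real analytic hypersurface into a compact strictly pseudoconvex algebraic hypersurface continues holomorphically along every path in the source. Hence $f$ is holomorphic near all of $M$.

Fix $a\in M$. In an affine chart near $(a,a)$, write
$$\langle f(z),f(w)\rangle-1=\beta(z,\bar w)\rho(z,\bar w).\tag{3.4.2}$$
By Trépreau's theorem [T], holomorphic functions near a piece of $M$ around the minimal point $a$ extend to a fixed one-sided neighborhood of $a$. Consequently $\|f\|\le1$ on that side. The pluriharmonic function $1-\operatorname{Re}\langle f,f(a)\rangle$ is nonnegative there and vanishes at $a$. It is not identically zero, since $f$ is nonconstant. The Hopf lemma gives $\beta(a,\bar a)\ne0$.

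Suppose that $b\in M\cap Q_a$. By (1.1.1), $f(b)=f(a)$, and so $\langle f(z),f(a)\rangle=1$ for $z\in Q_b$. We have $a\in Q_b$, and (3.4.2) shows that $Q_b\subset Q_a$ near $a$. The polynomials $\rho(\cdot,\bar a)$ and $\rho(\cdot,\bar b)$ are irreducible, so they are proportional. Since the matrix of $\rho$ is invertible, $a=b$. This is (G1).

Suppose that $v\in T_a$ and $L_a(v)=0$. By (3.4.1), $df(a)v=0$. Differentiate (3.4.2) with respect to $\bar w$ in the direction $\bar v$ at $w=a$. We find that $\partial_{\bar v}\rho(\cdot,\bar a)$ vanishes on $Q_a$ near $a$. It is therefore a constant multiple of $\rho(\cdot,\bar a)$. Invertibility of the matrix of $\rho$ gives $v=0$. This is (G2). $\square$

*Proof of Theorem 4.* Assume (A1)–(A3). By Lemma 3.2.1 and Proposition 3.1.1, a holomorphic mapping of a piece of $\{\rho=0\}$ into a sphere is rational. It satisfies $\langle f(z),f(w)\rangle=1$ on the irreducible variety $\mathcal M$. By Proposition 3.2.3, it is constant. $\square$
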